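\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[hscale=0.70,vscale=0.775,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\de}{\partial}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\lotimes}{\otimes^{\mathbf L}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
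\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\length}{length}

\title{Tangent sheaves of finite projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a locally
complete intersection of characteristic zero is smooth wherever its tangent
sheaf has finite projective dimension. This settles the Herzog--Vasconcelos
conjecture for complete intersections and extends the theorem of K\"allstr\"om,
in which the tangent sheaf is assumed to be locally free. We also determine
exactly which sheaves of reflexive differentials on a normal locally complete
intersection have finite projective dimension, and deduce a solution of Graf's
generalized Lipman--Zariski problem for these spaces.
\end{abstract}

\maketitle

\section{Introduction}

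The problem of recognizing smooth points from the tangent sheaf
$\Theta_X = (\Om^1_X)^*$ goes back to Zariski and Lipman \cite{Lip65}, who asked
whether a variety $X$ of characteristic zero with $\Theta_X$ locally free must be
smooth. The answer is positive for hypersurfaces \cite{SS72}, in the graded case
\cite{Hoc77}, when the singular locus has codimension at least three
\cite{vSS85,Fle88}, for log terminal singularities \cite{GKKP11}, and, by a
theorem of K\"allstr\"om \cite{Kal11}, for locally complete intersections. A
normal surface for which the answer is negative was announced recently in
\cite{OAI26}.

Herzog and Vasconcelos proposed a homological version of the problem. They
conjectured that if a stalk $\Theta_{X,x}$ has finite projective dimension, then
it is free. The assertion that $x$ is then a smooth point is known as the strong
Zariski--Lipman conjecture; see \cite{Her94,JM22} for accounts of both
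statements. Positive results are available for quasi-homogeneous complete
intersections with an isolated singularity \cite{Her94}, for affine semigroup
rings \cite{MP99}, and under additional vanishing or depth hypotheses
\cite{JM22}. To our knowledge, without a grading the conjecture has remained open
even for isolated hypersurface singularities of dimension three. Note that
$\Theta_{X,x}$ is a second syzygy, so the difference between finite projective
dimension and freeness first appears in depth three. In particular, a surface
cannot be a counterexample to the conjecture of Herzog and Vasconcelos.

We prove both conjectures for all locally complete intersections. Throughout, a
\emph{space} is either a complex analytic space or a scheme of finite type over a
field of characteristic zero, and points are closed points.

\begin{introtheorem}
\label{th:tangent}
Let $X$ be a locally complete intersection space. Then $X$ is smooth at a point
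$x$ if and only if $\Theta_{X,x}$ has finite projective dimension over
$\cO_{X,x}$.
\end{introtheorem}

No assumption is made on the singular locus, and $X$ need not be reduced. Some
further classes of singularities are covered by Corollary~\ref{cor:beyond}. We do
not settle the Herzog--Vasconcelos conjecture for arbitrary singularities.

The approach is related to de Fernex's work on the complex Plateau problem
\cite{dF18}. For a normal space of dimension $n$, he considers the cokernel,
introduced in \cite{DGY16}, of the map from the $n$-th exterior power of the
reflexive differentials to the canonical sheaf $\omega_X$. He shows that if
$\omega_X$ is invertible and this cokernel vanishes, then the reflexive
differentials are locally free, and he concludes by known cases of the
Zariski--Lipman conjecture. We too detect smoothness through the surjectivity of
a top exterior power onto $\omega_X$, here using K\"ahler differentials. The new
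point is that surjectivity can be forced by a homological hypothesis. On a
locally complete intersection we have
\[
\coker\big(\wedge^n\Om^1_X \to \omega_X\big) = \omega_X/\cJ_X\omega_X ,
\]
where $\cJ_X$ is the Jacobian ideal, and we prove the following property of this
ideal.

\begin{introtheorem}
\label{th:jacobian}
Let $X$ be a locally complete intersection space and let $x \in X$. Then no
nonzero finitely generated $\cO_{X,x}$-module of finite projective dimension is
annihilated by $\cJ_{X,x}$.
\end{introtheorem}

The proofs of these two theorems use no case of the Zariski--Lipman conjecture.
They therefore also give an independent proof of K\"allstr\"om's theorem, which
is an input in \cite{dF18}. The argument retains some force in positive
characteristic: if the tangent module of an isolated complete intersection
singularity has finite projective dimension, then the characteristic divides the
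Tjurina number (Theorem~\ref{th:charp}).

Theorem~\ref{th:jacobian} is proved by computing the trace of an identity map. In
dimension zero it reduces to the nonvanishing of the Jacobian determinant of an
Artinian complete intersection, which follows from the trace formula of Scheja
and Storch \cite{SS75}. The principle that lengths are traces of top degree
differential forms is developed in \cite{ALJ89}. Our tools are Tate's resolution
\cite{Tat57}, applied to the diagonal as in \cite{Wol72}, and the passage from
complete intersections to exterior algebras as in \cite{AI10}.

On a normal locally complete intersection, $\Theta_X$ is locally isomorphic to
$\Om_X^{[n-1]}$, where $\Om_X^{[p]} := (\Om_X^p)^{**}$. Graf \cite{Gra15} asked
whether the freeness of $\Om_X^{[p]}$ for some $1 \le p \le n-1$ implies
smoothness. He showed that this fails in general, but holds for hypersurfaces
that are smooth in codimension two. Miller and Vassiliadou \cite{MV19} extended
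the positive result to complete intersections that are smooth in codimension two.
A version of Theorem~\ref{th:jacobian} for complexes allows us to remove this
restriction and to answer the homological form of the question as well.

\begin{introtheorem}
\label{th:forms}
Let $X$ be a normal locally complete intersection space of dimension $n$, let
$x \in X$, and let $1 \le p \le n-1$. Then $\Om_{X,x}^{[p]}$ has finite
projective dimension if and only if every component of $X_\sing$ through $x$ has
codimension at least $p+2$. It is free if and only if $X$ is smooth at $x$.
\end{introtheorem}

The sufficiency of the condition on the codimension is well known (cf.\
\cite{MV19}), and our contribution is its necessity.
Theorem~\ref{th:polyvector} gives a statement that does not require normality.

\section{Preliminaries}

Let $X$ be a locally complete intersection space of dimension $n$ at a point $x$.
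We write
\[
\cO := \cO_{X,x} = P/(f_1,\dots,f_c),
\]
where $P$ is a local ring (algebraic or analytic) of an affine space with
coordinates $z_1,\dots,z_N$, the $f_i$ form a regular sequence, and $N = n+c$. We
may assume that $c \ge 1$. The module $\Om^1_{X,x}$ is the cokernel of the
transpose of the Jacobian matrix $(\de f_i/\de z_j)$, and hence there is an exact
sequence
\begin{equation}
\label{eq:T1}
0 \to \Theta_{X,x} \to \cO^N \xrightarrow{(\de f_i/\de z_j)} \cO^c \to T^1 \to 0,
\end{equation}
which defines $T^1$.

We denote by $I_c(\Phi)$ the ideal generated by the $c \times c$ minors of a
matrix $\Phi$. Thus $\cJ_{X,x} = I_c(\de f_i/\de z_j)$. This ideal cuts out the
singular locus, and it annihilates $T^1$ by Cramer's rule. Under the adjunction
isomorphism, the map $\wedge^n\Om^1_X \to \omega_X$ is exterior multiplication by
$df_1 \wedge \dots \wedge df_c$, so its image is $\cJ_X\omega_X$.

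The following standard lemma lets us work at the generic point of a subspace.

\begin{lemma}
\label{lem:localize}
Let $R$ be the completion of the localization of $\cO$ at a prime ideal. Then
\[
R = K[[y_1,\dots,y_d]]/(f_1,\dots,f_c)
\]
for a field $K$ of characteristic zero and some $d \le N$, in such a way that
invertible column operations over $R$ transform $(\de f_i/\de z_j)$ into a matrix
$\Phi$ whose first $d$ columns form the matrix $(\de f_i/\de y_j)$.
\end{lemma}

\begin{proof}
Let $\fp \subset P$ be the corresponding prime and let $d$ be its height. By
generic smoothness, there are $y_1,\dots,y_d \in \fp$ whose Jacobian matrix has
rank $d$ modulo $\fp$. They form a regular system of parameters of $P_\fp$. After
renumbering the coordinates, the functions $y_1,\dots,y_d,z_{d+1},\dots,z_N$ have
invertible Jacobian matrix over $P_\fp$. Let $D_1,\dots,D_N$ be the dual basis of
the module $\bigoplus_j P_\fp\,\de/\de z_j$. These derivations commute, since
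their brackets belong to this module and kill the $N$ functions.

The $D_j$ extend to the completion $Q$ of $P_\fp$. The map
\[
g \mapsto \sum_{\alpha \in \mathbb{N}^d}
\frac{(-y)^\alpha}{\alpha!}\, D_1^{\alpha_1}\cdots D_d^{\alpha_d}(g)
\]
is a ring endomorphism of $Q$ that kills $y_1,\dots,y_d$ and induces the identity
on the residue field. Its image is therefore a coefficient field $K$, and $K$ is
annihilated by $D_1,\dots,D_d$. Hence $Q = K[[y_1,\dots,y_d]]$ and
$D_j = \de/\de y_j$ for $j \le d$. We take $\Phi = (D_jf_i)$.
\end{proof}

We will use differential graded (dg) algebras and modules, for which we refer to
\cite{Avr98} and \cite[Section~6]{FHT01}. Gradings are homological and
differentials are denoted by $\de$. A complex of modules over a ring is
\emph{perfect} if it is quasi-isomorphic to a bounded complex of finitely
generated projective modules. For a complex $G$ of finite total dimension over a
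field $K$, we set
\[
\chi(G) := \sum_i (-1)^i \dim_K G_i = \sum_i (-1)^i \dim_K H_i(G).
\]

Let $\La$ be the exterior algebra over $K$ on generators $e_1,\dots,e_c$ of
degree one, with zero differential. We write $\La_+$ for its augmentation ideal
and set
\[
\bar\La := \La/(e_1\cdots e_c).
\]

\begin{lemma}
\label{lem:exterior}
Let $C$ be a dg $\La$-module of finite dimension over $K$ such that
$K \lotimes_\La C$ has finite dimensional total homology. Let $t \colon C \to K$
be a morphism of dg $\La$-modules, and let $\phi \colon \bar\La \to C$ be a
morphism in the derived category of $\La$. Then $t$ vanishes on the class
$\phi_*[1] \in H_0(C)$.
\end{lemma}

\begin{proof}
Let $L \to C$ be a minimal semifree resolution. Thus $L = \La \otimes_K V$ as a
graded module and $\de L \subset \La_+L$. The graded vector space
$V \cong H(K \lotimes_\La C)$ is finite dimensional. The dg submodules
$\La \otimes V_{\le i}$ form a finite filtration of $L$, split as a filtration of
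graded modules, whose quotients are finite sums of shifts of $\La$.

Since $\La$ is isomorphic to a shift of $\Hom_K(\La,K)$, the functor
$\Hom_\La(-,\La)$ takes acyclic dg modules to acyclic complexes. By the
filtration, so does $\Hom_\La(-,L)$. It follows that $\phi$ is represented by a
morphism of dg modules $\psi \colon \bar\La \to L$. The element $\psi(1)$ is
annihilated by $e_1\cdots e_c$. As $L$ is free as a graded module, this means
that $\psi(1) \in \La_+L$, and the composition $L \to C \to K$ vanishes on
$\La_+L$.
\end{proof}

\section{Proofs of Theorems \ref{th:tangent} and \ref{th:jacobian}}

Both theorems follow from the next proposition. In this section we only need the
case where $A$ is a quotient ring of $R$ and $G$ is a module. The general case is
used for Theorem~\ref{th:forms}.

\begin{proposition}
\label{prop:trace}
Let $K$ be a field and let $R = K[[y_1,\dots,y_d]]/(f_1,\dots,f_c)$, where
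$c \ge 1$ and the $f_i$ form a regular sequence in the maximal ideal. Let $A$ be
a nonnegatively graded, graded-commutative dg $R$-algebra. If $K$ has positive
characteristic, assume that $A = A_0$. Suppose that there is a $c \times d$
matrix $(a_{ij})$ with entries in $A_0$ such that
\begin{enumerate}
\item each $a_{ij} - \de f_i/\de y_j$ is a boundary in $A$, and
\item all $c \times c$ minors of $(a_{ij})$ are zero.
\end{enumerate}
Let $G$ be a dg $A$-module that is finite dimensional over $K$ and perfect as a
complex of $R$-modules. Then $\chi(G) = 0$ in $K$.
\end{proposition}

We first set up the proof. Let $y' = (y_1',\dots,y_d')$ be a second set of
variables, and let
\[
R^e := K[[y,y']]/(f(y),f(y')).
\]
This is a flat algebra over each of the subrings $R = K[[y]]/(f(y))$ and
$R' = K[[y']]/(f(y'))$, and $R^e/(y-y') = R$. Let
\[
B := R^e \otimes_K \wedge(\xi_1,\dots,\xi_d), \qquad \de\xi_j = y_j - y_j',
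\]
be the Koszul complex of the diagonal. Choose $g_{ij} \in K[[y,y']]$ with
\[
f_i(y) - f_i(y') = \sum_j g_{ij}(y,y')\,(y_j - y_j').
\]
Differentiating and setting $y' = y$ gives
\begin{equation}
\label{eq:diagonal}
g_{ij}(y,y) = \de f_i/\de y_j .
\end{equation}
The elements $\sum_j g_{ij}\xi_j \in B_1$ are cycles. Sending $e_i$ to the $i$-th
of them defines a morphism of dg algebras $\La \to B$.

The complex $E := \Hom_K(G,G)$ is a complex of $R^e$-modules, with $y$ acting on
the target and $y'$ on the source. Power series act because $G$ is annihilated by
a power of the maximal ideal of $R$. We consider the dg $\La$-module
\[
C := B \otimes_{R^e} E ,
\]
which is finite dimensional over $K$, and the cycle
$\zeta := 1 \otimes \mathrm{id}_G \in C_0$.

\begin{lemma}
\label{lem:bounded}
The total homology of $K \lotimes_\La C$ is finite dimensional.
\end{lemma}

\begin{proof}
Let $\La\langle v\rangle$ be obtained from $\La$ by adjoining divided power
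variables $v_1,\dots,v_c$ of degree two with $\de v_i = e_i$. This is a semifree
resolution of $K$ over $\La$. Setting
$B\langle v\rangle := \La\langle v\rangle \otimes_\La B$, we get
\[
K \lotimes_\La C \simeq B\langle v\rangle \otimes_{R^e} E .
\]
In the ring $R[[y']]$, both $f(y')$ and $y-y'$ are regular sequences, and the
$g_{ij}$ express the first in terms of the second, up to sign. By
\cite[Theorem~4]{Tat57}, $B\langle v\rangle$ is a free resolution of $R$ over
$R^e$.

Let $G^\vee = \Hom_K(G,K)$ and $F := B\langle v\rangle \otimes_{R'} G^\vee$. The
map $B\langle v\rangle \to R$ is a quasi-isomorphism of bounded below complexes
of flat $R'$-modules, so it induces an $R$-linear quasi-isomorphism
$F \to G^\vee$. The terms of $F$ are free over $R$, because
$R^e \otimes_{R'} V = R \otimes_K V$ for every $R'$-module $V$ of finite length.
Since $E \cong G \otimes_K G^\vee$, we obtain
\[
B\langle v\rangle \otimes_{R^e} E \cong G \otimes_R F \simeq G \lotimes_R G^\vee .
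\]
The last complex has finite dimensional total homology because $G$ is perfect and
$G^\vee$ is finite dimensional.
\end{proof}

\begin{lemma}
\label{lem:factor}
There is a morphism $\phi \colon \bar\La \to C$ in the derived category of $\La$
such that $\phi_*[1] = [\zeta]$.
\end{lemma}

\begin{proof}
Regard $A$ as an algebra over $R^e$ through the map $R^e \to R$. The action of
$A$ on $G$ gives a morphism of complexes $A \to E$, which is $R^e$-linear since
$A$ acts by $R$-linear maps. It induces a morphism of dg $\La$-modules
\[
C_A := B \otimes_{R^e} A \to C, \qquad 1 \mapsto \zeta .
\]
Here $C_A = A \otimes_K \wedge(\xi_1,\dots,\xi_d)$ is a graded-commutative dg
algebra in which $\de\xi_j = 0$. By \eqref{eq:diagonal}, $e_i$ acts on it as
multiplication by
\[
h_i := \sum_j \frac{\de f_i}{\de y_j}\,\xi_j .
\]

Let $C_A'$ be the same dg algebra, with $e_i$ acting instead by the cycle
$h_i' := \sum_j a_{ij}\xi_j$. The coefficients of $h_1'\cdots h_c'$ are the
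$c \times c$ minors of $(a_{ij})$, so this product is zero. Hence there is a
morphism of dg $\La$-modules $\bar\La \to C_A'$ sending $1$ to $1$. If $A = A_0$,
then $h_i' = h_i$ and we are done.

Otherwise $K$ has characteristic zero. By hypothesis (1), we can write
$h_i' - h_i = \de\sigma_i$ with $\sigma_i \in C_A$ of degree two. Let
$D = K[w] \oplus K[w]\,dw$ be the de Rham algebra of the affine line, with $dw$
in degree $-1$. We make $D \otimes_K C_A$ into a dg $\La$-module by letting $e_i$
act as multiplication by the degree one cycle $h_i + \de(w\sigma_i)$. Evaluation
at $w=1$ and at $w=0$, with $dw$ sent to zero, gives quasi-isomorphisms of dg
$\La$-modules onto $C_A'$ and $C_A$, respectively. Both send $1$ to $1$. The
diagram
\[
\bar\La \to C_A' \xleftarrow{\ \simeq\ } D \otimes_K C_A
\xrightarrow{\ \simeq\ } C_A \to C
\]
defines the required morphism.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trace}]
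Consider the map $E \to K$ that sends an endomorphism $\alpha$ of degree zero to
$\sum_i (-1)^i \operatorname{tr}(\alpha|_{G_i})$ and vanishes in the other
degrees. It kills graded commutators. In particular, it kills the boundaries of
$E$ and the subcomplex $(y-y')E$. We obtain a morphism of complexes
\[
t \colon C = B \otimes_{R^e} E \to R \otimes_{R^e} E = E/(y-y')E \to K .
\]
The first arrow kills all multiples of the $\xi_j$, and hence $\La_+C$. Therefore
$t$ is $\La$-linear. By construction $t(\zeta) = \chi(G)$, while
Lemmas~\ref{lem:exterior}, \ref{lem:bounded}, and~\ref{lem:factor} give
$t(\zeta) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:jacobian}]
Suppose that $M \ne 0$ is a finitely generated $\cO$-module of finite projective
dimension annihilated by $\cJ_{X,x}$. Apply Lemma~\ref{lem:localize} to a minimal
prime of the support of $M$. Since $R$ is flat over $\cO$, the module
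$G := M \otimes_\cO R$ has finite projective dimension over $R$. It is nonzero
and of finite length by the choice of the prime. It is annihilated by
$I_c(\Phi)$, and hence is a module over $A := R/I_c(\de f_i/\de y_j)$.
Proposition~\ref{prop:trace} gives $\dim_K G = 0$ in $K$, which is impossible in
characteristic zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tangent}]
At a smooth point the tangent sheaf is free. Conversely, if $\Theta_{X,x}$ has
finite projective dimension, then so does $T^1$, by \eqref{eq:T1}. Since $T^1$ is
annihilated by $\cJ_{X,x}$, Theorem~\ref{th:jacobian} shows that $T^1 = 0$. The
Jacobian matrix then has rank $c$ at $x$. Thus $\wedge^n\Om^1_X \to \omega_X$ is
surjective at $x$, and $x$ is a smooth point.
\end{proof}

In the criterion of \cite{dF18} for locally complete intersections, the vanishing
of the cokernel can now be replaced by a weaker condition.

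\begin{corollary}
\label{cor:plateau}
A normal locally complete intersection space $X$ of dimension $n$ is smooth at
$x$ if and only if the stalk at $x$ of
$\coker\big(\wedge^n\Om_X^{[1]} \to \omega_X\big)$ has finite projective
dimension.
\end{corollary}

\begin{proof}
The stalk is zero if $x$ is smooth. In general it is a quotient of
$(\omega_X/\cJ_X\omega_X)_x$, so if it has finite projective dimension then it
vanishes by Theorem~\ref{th:jacobian}. As in \cite{dF18}, this makes
$\Om_X^{[1]}$ free near $x$. Indeed, there are $n$ local sections whose exterior
product generates $\omega_X$. They define a map $\cO_X^n \to \Om_X^{[1]}$ of
reflexive sheaves near $x$, which is an isomorphism on the smooth locus and hence
everywhere. Therefore $\Theta_{X,x}$ is free, and Theorem~\ref{th:tangent}
applies.
\end{proof}

\begin{corollary}
\label{cor:beyond}
Let $X$ be a normal complex algebraic variety and let $x \in X$. Assume that
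either
\begin{enumerate}
\item $\cO_{X,x}$ is Cohen--Macaulay of embedding codimension at most two, or
\item there is a finite surjective morphism $\pi \colon Y \to X$, \'etale in
codimension one, from a normal locally complete intersection variety $Y$.
\end{enumerate}
If $\Theta_{X,x}$ has finite projective dimension, then $X$ is smooth at $x$.
\end{corollary}

\begin{proof}
After shrinking $X$, the sheaf $\Theta_X$ has a finite free resolution. Taking
determinants on the smooth locus shows that $\omega_X$ is trivial. In case (1),
the ring $\cO_{X,x}$ is thus Gorenstein of codimension at most two. By Serre's
theorem \cite[Corollary~21.20]{Eis95} it is a complete intersection, and
Theorem~\ref{th:tangent} applies.

In case (2), dualizing a local presentation of $\Om_X^1$ gives an exact sequence
\[
0 \to \Theta_X \to \cO_X^a \to \cO_X^b \to \mathcal{D} \to 0
\]
in which $\mathcal{D}$ has finite projective dimension. Since $\pi_*\cO_Y$ is
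maximal Cohen--Macaulay, the acyclicity lemma \cite{PS73} shows that a finite
free resolution of $\mathcal{D}$ remains acyclic on $Y$. Hence $\pi^*\Theta_X$
has finite projective dimension and equals $(\pi^*\Om_X^1)^*$. This reflexive
sheaf agrees with $\Theta_Y$ in codimension one, so
$\pi^*\Theta_X \cong \Theta_Y$. By Theorem~\ref{th:tangent}, $Y$ is smooth. Then
$\Theta_X$ is locally free and $X$ is log terminal, so $X$ is smooth by
\cite[Theorem~6.1]{GKKP11}.
\end{proof}

For isolated singularities we do not need Lemma~\ref{lem:localize}, and the
argument works over any field.

\begin{theorem}
\label{th:charp}
Let $R = K[[y_1,\dots,y_d]]/(f_1,\dots,f_c)$ be a complete intersection over a
field of positive characteristic, and assume that the Tjurina number
\[
\tau := \dim_K \coker\big((\de f_i/\de y_j) \colon R^d \to R^c\big)
\]
is finite. If $\Der_K(R)$ has finite projective dimension, then the
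characteristic of $K$ divides $\tau$.
\end{theorem}

\begin{proof}
The kernel of the displayed map is $\Der_K(R)$, so its cokernel $G$ has finite
projective dimension. Apply Proposition~\ref{prop:trace} to $G$ and
$A = R/I_c(\de f_i/\de y_j)$.
\end{proof}

\begin{remark}
Every positive multiple $m$ of the characteristic occurs. For the hypersurface
$y_1y_2 + y_3y_4 + y_5^m = 0$, the Jacobian ideal is generated by the $R$-regular
sequence $y_1,\dots,y_4$. Hence $\tau = m$, and $\Der_K(R)$ has projective
dimension two.
\end{remark}

\section{Proof of Theorem \ref{th:forms}}

We work with the sheaves of polyvector fields $\Theta_X^q := (\Om_X^q)^*$. For
$q > 1$, the role of $T^1$ is played by a complex, and we have to show that its
Euler characteristic is not zero. We begin by recalling the two results that are
needed for this.

Let $\Phi \colon F \to W$ be a map of free modules of ranks $N = n+c$ and $c$
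over a Noetherian ring, and let $1 \le q \le n$. The generalized Koszul complex
$\cC^q(\Phi)$ of \cite[Section~A2.6]{Eis95} has terms
\[
\cC^q(\Phi)_i =
\begin{cases}
\wedge^i F \otimes \Sym^{q-i}W & \text{for } 0 \le i \le q,\\
\wedge^{c+i-1}F \otimes (\Sym^{i-q-1}W)^* & \text{for } q+1 \le i \le n+1.
\end{cases}
\]
The differential $\de_{q+1}$ is contraction with $\wedge^c\Phi$, and the other
differentials are contractions with $\Phi$. The construction commutes with base
change, and the complex is exact where $\Phi$ is surjective. If $I_c(\Phi)$ has
grade $n+1$, then $\cC^q(\Phi)$ is a free resolution of $\Sym^q(\coker\Phi)$
\cite[Theorem~A2.10]{Eis95}. The condition on the grade holds for a matrix of
indeterminates.

Write $\Om := \coker(\Phi^* \colon W^* \to F^*)$. The module $\wedge^k\Om$ is the
cokernel of $W^* \otimes \wedge^{k-1}F^* \to \wedge^kF^*$. Dualizing this
presentation for $k = q$, and using $\wedge^{c+q}F \cong \wedge^{n-q}F^*$ for
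$k = n-q$, we find
\begin{equation}
\label{eq:ends}
\ker\de_q \cong (\wedge^q\Om)^*, \qquad \coker\de_{q+2} \cong \wedge^{n-q}\Om .
\end{equation}

The second result collects theorems of Serre and Lichtenbaum on the homology
$H_i(u;M)$ of a Koszul complex $\Kos(u;M)$.

\begin{lemma}
\label{lem:koszul}
Let $u = (u_1,\dots,u_r)$ be a regular sequence in the maximal ideal of a
Noetherian local ring, and let $M \ne 0$ be a finitely generated module such that
$M/uM$ has finite length.
\begin{enumerate}
\item For $m \gg 0$, the subcomplex of $\Kos(u;M)$ with terms
$(u)^{m-i}\Kos(u;M)_i$ is acyclic.
\item If $1 \le q \le r - \dim M$, then
$\sum_{i<q}(-1)^i \length H_i(u;M) \ne 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) is proved in \cite[Chapter~IV, A.3]{Ser00}. For (2), set
\[
\chi_k := \sum_{i \ge k}(-1)^{i-k}\length H_i(u;M).
\]
By the same reference, $\chi_0 = 0$ because $\dim M < r$. The sum in (2) is
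therefore equal to $\pm\chi_q$. For $q \ge 1$ one has $\chi_q \ge 0$, with
equality only if $H_i(u;M) = 0$ for all $i \ge q$ \cite[Theorem~1]{Lic66}. The
top nonzero Koszul homology module is in degree
$r - \depth M \ge r - \dim M \ge q$. Hence $\chi_q > 0$.
\end{proof}

The next theorem contains both Theorem~\ref{th:tangent} and
Theorem~\ref{th:forms}.

\begin{theorem}
\label{th:polyvector}
Let $X$ be a locally complete intersection space of dimension $n$ at $x$, and let
$1 \le q \le n$. Then $\Theta^q_{X,x}$ has finite projective dimension if and
only if every component of $X_\sing$ through $x$ has codimension at least
$n+2-q$. In this case $\Theta^q_{X,x} \cong \Om^{n-q}_{X,x}$.
\end{theorem}

\begin{proof}
Assume first the condition on the codimension, and let $\cC$ be the complex
$\cC^q$ of the Jacobian matrix over $\cO$. The complex of free modules
\[
0 \to \cC_{n+1} \to \dots \to \cC_q \to \cC_{q-1}
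\]
has length $n+2-q$. It is exact at every prime of height less than $n+2-q$, since
such primes lie outside the singular locus. As $\cO$ is Cohen--Macaulay, the
acyclicity lemma \cite{PS73} shows that it is exact. By \eqref{eq:ends}, the
terms of degree at least $q+1$ then form a finite free resolution of
$\Theta^q_{X,x} \cong \Om^{n-q}_{X,x}$.

For the converse, suppose that $\Theta^q_{X,x}$ has finite projective dimension
and that $\cJ_{X,x}$ has a minimal prime of height $s \le n+1-q$. Let $R$, $K$,
and $\Phi$ be given by Lemma~\ref{lem:localize} for this prime. Then
$\dim R = s$, and $\coker\Phi$ is nonzero and of finite length. By flatness and
\eqref{eq:ends}, the kernel of $\de_q$ in $\cC^q(\Phi)$ has finite projective
dimension over $R$. Therefore the truncation
\[
\tau_{<q}\,\cC^q(\Phi) \simeq
\big[\,\cC^q(\Phi)_q/\ker\de_q \to \cC^q(\Phi)_{q-1} \to \dots \to
\cC^q(\Phi)_0\,\big],
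\]
which retains the homology in degrees less than $q$, is a perfect complex. We
will represent it by a dg module to which Proposition~\ref{prop:trace} applies.

Let $Z = (Z_{ij})$ be a $c \times N$ matrix of indeterminates, and let $u$ be the
sequence of the $r = cN$ elements $Z_{ij} - \Phi_{ij}$. Let $S$ be the
localization of $R[Z]$ at the ideal generated by $u$ and the maximal ideal of
$R$. Then $u$ is a regular sequence in $S$, and $S/(u) = R$. The complex
$\cC^q(Z)$ is a free resolution of the $S$-module
\[
M := \Sym^q(\coker Z).
\]
This gives $S$-linear, hence $R$-linear, quasi-isomorphisms
\begin{equation}
\label{eq:generic}
\cC^q(\Phi) \xleftarrow{\ \simeq\ } \cC^q(Z) \otimes_S \Kos(u;S)
\xrightarrow{\ \simeq\ } \Kos(u;M).
\end{equation}
The module $M/uM = \Sym^q(\coker\Phi)$ is nonzero and of finite length. Moreover,
$M$ is annihilated by $I_c(Z)$, which has height $n+1$. Thus
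$\dim M \le s + r - (n+1)$, and
\begin{equation}
\label{eq:range}
r - \dim M \ge n+1-s \ge q .
\end{equation}

The complex $\Kos(u;M)$ is a dg module over the dg $R$-algebra
\[
A := \Kos\big(u;S/I_c(Z)\big).
\]
For $j \le d$, let $a_{ij} \in A_0$ be the class of $Z_{ij}$. The $c \times c$
minors of $(a_{ij})$ vanish. Each difference $a_{ij} - \de f_i/\de y_j$ is the
class of a member of $u$, so it is a boundary. Hence $A$ satisfies the hypotheses
of Proposition~\ref{prop:trace}.

The acyclic subcomplex in Lemma~\ref{lem:koszul}(1) is a dg $A$-submodule of
$\Kos(u;M)$. The quotient $G'$ by this subcomplex has finite length over $S$, and
so is finite dimensional over $K$. Since $A$ is nonnegatively graded,
$G'_{\ge q} + \de G'_q$ is a dg submodule of $G'$. We set
\[
G := G'/\big(G'_{\ge q} + \de G'_q\big).
\]
By \eqref{eq:generic}, $G$ is isomorphic to $\tau_{<q}\,\cC^q(\Phi)$ in the
derived category of $R$, and hence is perfect. As $K$ has characteristic zero,
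Proposition~\ref{prop:trace} gives
\[
0 = \chi(G) = \sum_{i<q}(-1)^i\length H_i(u;M).
\]
In view of \eqref{eq:range}, this contradicts Lemma~\ref{lem:koszul}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:forms}]
On the smooth locus, exterior multiplication identifies $\Om_X^p$ with
$\Theta_X^{n-p} \otimes \omega_X$. Since $X$ is normal and $\omega_X$ is
invertible, it follows that $\Om_{X,x}^{[p]} \cong \Theta_{X,x}^{n-p}$. The first
assertion is therefore the case $q = n-p$ of Theorem~\ref{th:polyvector}.

If $\Om_{X,x}^{[p]}$ is free, then the same theorem shows that $\Om_{X,x}^p$ is
isomorphic to it, and so is free of rank $\binom{n}{p}$. Let $e \ge n$ be the
minimal number of generators of $\Om_{X,x}^1$. Then
$\binom{e}{p} = \binom{n}{p}$. Since $1 \le p \le n$, this forces $e = n$, and
$X$ is smooth at $x$. The converse is clear.
\end{proof}

\end{document}
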